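\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\sE}{\mathsf E}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}.}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Complex zeroes and variational solutions]{Complex zeroes under differential flows and variational solutions of Hamilton--Jacobi equations}
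\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the hydrodynamic limit of complex zeroes under a general linear differential flow. Let a polynomial of degree $n$ evolve by $\partial_tP=n\cH_n(t)P$, where $\cH_n(t)$ is any semiclassical differential operator of fixed order preserving the polynomials of degree at most $n$. Suppose that the initial zeroes have a limiting density in $L^r$, $r>2$. We prove that, until the complex characteristics explode, the zeroes have a limit which depends only on this density and on the symbol $H$ of the operator. The characteristics are allowed to cross. The logarithmic potential of the limit is the Chaperon--Sikorav--Viterbo variational solution of
$$
\partial_tu=\Re H(t,z,2\partial_zu).
$$
After the explosion time a limit need not exist. We also treat powers of operators with complete characteristics, which includes repeated differentiation of trigonometric polynomials with complex zeroes.
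\end{abstract}

\maketitle

\section{Main results}

\subsection{Introduction}
We regard a non-zero polynomial $P$ of degree at most $n$ as having $n$ zeroes on the Riemann sphere $\bS$, and write $\mu[P]$ for their empirical distribution. Suppose that $\mu[P_n]\to\mu$ and that $P_n$ is subjected to a linear differential evolution for a macroscopic time. Do the zeroes still have a limit, is it determined by $\mu$, and what is it? Kabluchko~\cite[Section~1.1]{K} discusses this problem for repeated differentiation, and Jalowy~\cite[Section~1.1]{J} states it as an open question for general evolution operators. Previous work falls into three groups.

\step{Zeroes on a line or a circle}
For operators preserving real-rootedness, the answer comes from free probability. Differentiation of real-rooted trigonometric polynomials leads to the free unitary Poisson process~\cite{K}, and large classes of other flows are treated by Campbell and Jalowy~\cite{CJ}.

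\step{Transport along characteristics}
For complex zeroes, Hall and Ho~\cite{HH} and Hall, Ho, Jalowy and Kabluchko~\cite{HHJK} proposed that the zeroes follow the characteristics of a first-order equation for the logarithmic potential. Results of this kind are known for the operators $z^a\partial_z^b$ acting on polynomials with independent coefficients~\cite{HHJK}, for differentiation with rotationally invariant independent zeroes~\cite{J,OR}, and for the heat flow with independent zeroes at small times~\cite{J}. Once characteristics cross, one needs a rule for choosing among them.

\step{Contour integrals}
B\o gvad, H\"agg and Shapiro~\cite{BHS} handled derivatives of powers of a fixed polynomial by the saddle-point method. The work closest to ours is that of Hall and Vu~\cite{HV}. For the heat flow $\exp(-t\partial_z^2/2n)$ and compactly supported $\mu$ with Lipschitz Cauchy transform, they prove convergence at all times and for all sequences $P_n$. Their limit is a minimum--maximum over planar contours. They leave aside the multiplicative heat flow and raise the question of weaker assumptions on $\mu$. They also report a preprint of Chandler applying contour methods to repeated differentiation and the heat flow, which we have not consulted.

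\medskip
These contour arguments start from an explicit one-dimensional integral for the evolution, and a general operator has none. We show that there is nevertheless one selection rule for all operators, namely the graph selector of symplectic topology.

\subsection{Main result}
Identify $P$ with the binary form $P(Z)=Z_2^nP(Z_1/Z_2)$, where $Z\in\C^2$ is a column vector, and put $\sE_{ab}=\frac1nZ_a\partial/\partial Z_b$. In the variable $z=Z_1/Z_2$, the matrix $(\sE_{ab})$ is obtained by substituting $\frac1n\partial_z$ for $p$ in
\begin{equation}\label{eq:M}
M(z,p)=\begin{pmatrix}zp&z-z^2p\\ p&1-zp\end{pmatrix}.
\end{equation}
Every differential operator of order at most $n$ preserving the polynomials of degree at most $n$ is a polynomial in the $\sE_{ab}$; see~\cite{Tu}. We consider
\begin{equation}\label{eq:op}
\cH_n(t)=\sum_\alpha c_{\alpha,n}(t)\,\sE^\alpha,\qquad c_{\alpha,n}(t)=c_\alpha(t)+O(1/n).
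\end{equation}
Here $\sE^\alpha$ runs through a fixed finite set of words in the $\sE_{ab}$. The coefficients are complex and piecewise continuous in $t\geq0$, and the error is locally uniform. The \emph{symbol} $H(t,m)=\sum_\alpha c_\alpha(t)m^\alpha$ is a polynomial on the space $\sM$ of complex $2\times2$ matrices. We abbreviate $H(t,M(z,p))$ to $H(t,z,p)$. Let $\cU_n(t,s)$ be the propagator of $\partial_tP=n\cH_n(t)P$.

Let $\sigma$ be the uniform probability measure on $\bS$. The \emph{potential} $\varphi[P]=\frac1n\log|P(Z)|-\log|Z|$ is a function on $\bS$, and $\mu[P]=\sigma+\frac1{2\pi}\Delta\varphi[P]$. Our only assumption on the initial polynomials is
\begin{equation}\label{eq:ass}
\mu[P_n]\to\mu\ \text{ weakly},\qquad d\mu/d\sigma\in L^r(\sigma)\ \text{ for some }2<r<\infty,
\end{equation}
with $\mu$ absolutely continuous. Then $\mu=\sigma+\frac1{2\pi}\Delta\varphi_0$ with $\varphi_0\in W^{2,r}(\bS)\subset C^1(\bS)$. We always multiply $P_n$ by constants so that $\varphi[P_n]\to\varphi_0$ in $L^1$.

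Put $U_0(Z)=\varphi_0([Z])+\log|Z|$. Gradients on $\sM$ are defined by $dH=\tr(\nabla H\,dm)$. The \emph{characteristic} issued from $w=[Z(0)]\in\bS$ is the solution of
\begin{equation}\label{eq:char}
\dot Z=-\nabla H(t,Z\Pi)\,Z,\qquad \dot\Pi=\Pi\,\nabla H(t,Z\Pi),\qquad \Pi(0)=2\partial_ZU_0(Z(0)),
\end{equation}
where $\Pi$ is a row vector. Note that $\Pi Z=1$. The matrix $M_t(w)=Z(t)\Pi(t)$ solves $\dot M=[M,\nabla H]$. In the chart~\eqref{eq:M} this reads $\dot z=-\partial_pH$, $\dot p=\partial_zH$, and the initial value of $p$ is the Cauchy transform of $\mu$ at $w$.

The \emph{explosion time} $T\in(0,\infty]$ is the supremum of those $t$ for which all characteristics exist on $[0,t]$. It has a positive lower bound depending only on $H$, $r$ and $\|d\mu/d\sigma\|_r$. The map $X_t(w)=[Z(t)]$ need not be injective for $t<T$.

\begin{theorem}\label{theo:main}
Assume~\eqref{eq:op} and~\eqref{eq:ass}, and let $0<t<T$. Let $\varphi_t$ be the variational solution with initial condition $\varphi_0$ (see Section~\ref{subsec:var}). Then $\varphi[\cU_n(t,0)P_n]\to\varphi_t$ in $L^1(\sigma)$, and hence
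$$
\mu[\cU_n(t,0)P_n]\longrightarrow\mu_t:=\sigma+\tfrac1{2\pi}\Delta\varphi_t\qquad\text{weakly on }\bS.
$$
The limit depends only on $H$ and $\mu$. If $H$ is continuous at time $t$, then for almost every $z$ the function $u=\varphi+\frac12\log(1+|z|^2)$ is differentiable at $(t,z)$ and satisfies
\begin{equation}\label{eq:HJ}
\partial_tu=\Re H(t,z,2\partial_zu).
\end{equation}
\end{theorem}

Where $u$ is smooth, the Laplacian of~\eqref{eq:HJ} is a convection equation for the density of zeroes, with velocity $-\partial_pH(t,z,2\partial_zu)$. The formal choice $H=\log p$ gives the equation conjectured in~\cite[Section~1.1]{K}.

\begin{example}[Flows which never explode]\label{ex:complete}
Let $H(t,m)=f_t(\tr(Y_tm))$, where the $f_t$ are polynomials and $Y_t\in\sM$ is piecewise constant. On each interval of constancy $\tr(YM)$ is conserved, so~\eqref{eq:char} is linear and $T=\infty$. Thus Theorem~\ref{theo:main} applies at all times to $\exp(tnf(\partial_z/n))$ and $\exp(tnf(z\partial_z/n))$ for every complex polynomial $f$. It also applies to arbitrary finite products of such operators, commuting or not. The additive and multiplicative heat flows are the cases $\deg f=2$.
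\end{example}

We turn to powers of an operator. Call a time-independent symbol $a$ \emph{complete} if every solution of $dM/ds=[M,\nabla a(M)]$ starting at a rank one idempotent extends to all $s\in\C$. Examples are $f(p)$, $f(zp)$ and $zp+f(p)$; the last family contains the Hermite operator. Write $\|P\|=\max_{|Z|=1}|P(Z)|$.

\begin{theorem}\label{theo:powers}
Let $\cA_n$ be a time-independent operator of the form~\eqref{eq:op} with complete symbol $a$, and assume~\eqref{eq:ass}. Let $t_*$ be the supremum of those $t$ for which $\frac1n\log\|\cA_n^{[tn]}P_n\|$ does not tend to $-\infty$. For all but countably many $t\in(0,t_*)$ and every sequence $k\sim tn$, the measures $\mu[\cA_n^kP_n]$ converge to a limit depending only on $a$, $\mu$ and $t$.
\end{theorem}

The limit is again a minimax, given in~\eqref{eq:powerlimit}. Differentiation of trigonometric polynomials corresponds to $a=i(zp-\frac12)$; see~\cite[Section~2.1]{K}. In this case $t_*=\infty$, so Theorem~\ref{theo:powers} is a counterpart of the main theorem of~\cite{K} for complex zeroes. We claim no priority for the case $a=p$ of ordinary differentiation. Singular measures, and in particular real-rooted polynomials, are excluded by~\eqref{eq:ass}. Some such assumption is needed even for the heat flow~\cite[Remark~1.13]{HV}.

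The condition $t<T$ cannot be dropped either.

\begin{theorem}\label{theo:counter}
Let $\cH_n=n^{-2}(z\partial_z^2-\frac n3\partial_z)=(\sE_{11}-\frac13)\sE_{21}$. Let $P_n$ be any polynomials of degree $n$ with all zeroes in the closed unit disk. Then there are arbitrarily large $t$ for which $\mu[e^{tn\cH_n}P_n]$ does not converge.
\end{theorem}

In Section~\ref{sec:reduction} we write the propagator exactly as the integral of a holomorphic form in a number of variables independent of $n$. The modulus of this form is controlled by a generating function of the classical flow, and Stokes' theorem gives the upper bound. The construction is a holomorphic version of Chaperon's broken geodesics~\cite{C84}. For the lower bound we choose a cycle through a single saddle point and show in Section~\ref{sec:saddle} that its contribution cannot cancel. For planar contours, this last scheme appears in~\cite[Section~5]{HV}; good contours for plurisubharmonic weights go back to Sj\"ostrand~\cite{Sj}. Section~\ref{sec:short} supplies the short-time estimate. Theorems~\ref{theo:powers} and~\ref{theo:counter} are proved in Sections~\ref{sec:powers} and~\ref{sec:counter}.

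\subsection{Variational solutions}\label{subsec:var}
We identify a rank one idempotent $M=Z\Pi$ with the covector $\Re(\Pi\,dZ)-d\log|Z|$ at $[Z]\in\bS$. Then $M_0(w)=d\varphi_0(w)$, and~\eqref{eq:char} is the Hamiltonian flow of $-\Re H$ on $T^*\bS$. The \emph{action} of a characteristic is
\begin{equation}\label{eq:action}
A_t(w)=U_0(Z(0))-\log|Z(t)|+\Re\int_0^t\bigl(H(\tau,Z\Pi)+\Pi\dot Z\bigr)\,d\tau .
\end{equation}

Suppose first that $\varphi_0$ is smooth. Let $V$ be a finite-dimensional real vector space with a non-degenerate quadratic form $q$. A \emph{generating function} is a smooth $S:\bS\times V\to\R$ with the following properties: $\partial_\xi(S-q)$ is bounded, $0$ is a regular value of $\partial_\xi S$, and $(d_xS,S)$ maps $\{\partial_\xi S=0\}$ diffeomorphically onto $\{(M_t(w),A_t(w)):w\in\bS\}$.

Let $E_0$ be an oriented maximal negative subspace of $q$. Call a cycle \emph{admissible} if it differs from $E_0$ by the boundary of a finite piecewise smooth chain with real coefficients. The \emph{variational solution} is
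\begin{equation}\label{eq:minimax}
\varphi_t(x)=\inf_{\Gamma\text{ admissible}}\ \max_{\xi\in\operatorname{supp}\Gamma}S(x,\xi).
\end{equation}
Generating functions exist by Sikorav's theorem~\cite{Si}. The Viterbo--Th\'eret theorem~\cite{V,Th} says that, for a Lagrangian Hamiltonian isotopic to the zero section over a closed manifold, they are unique up to fibrewise diffeomorphisms, addition of quadratic forms in new variables, and constants. Hence~\eqref{eq:minimax} does not depend on $S$. See~\cite{C91,R} for background.

For $\varphi_0\in C^1$, we define $\varphi_t$ as the uniform limit of the solutions with smooth initial conditions converging to $\varphi_0$ in $C^1$. The existence of this limit is checked in Section~\ref{subsec:gen}. The uniqueness theorem serves only to identify the limit in Theorem~\ref{theo:main}; the proof of convergence does not use it.

\begin{remark}
Unlike viscosity solutions, variational solutions do not form a semigroup. The zeroes behave in the same way. At a time $t>1$, the heat flow takes both $z^n$ and polynomials with zeroes uniform in the unit disk to the same semicircle law~\cite[Example~1.10]{HV}. Reversing the flow recovers two different measures. In Theorem~\ref{theo:main} this memory is carried by the Lagrangian $M_t(\bS)$.
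\end{remark}

\section{Proof of Theorem~\ref{theo:main}: Reduction to a finite-dimensional integral}\label{sec:reduction}

We shall use two standard facts about potentials~\cite[Theorems~3.2.12 and~3.2.13]{Ho}. A sequence $v_n$ of potentials which is bounded above either tends uniformly to $-\infty$ or has an $L^1$-convergent subsequence. If $v_n\to v$ in $L^1$, with $v$ the upper semicontinuous representative, then $\limsup v_n(x_n)\le v(x)$ whenever $x_n\to x$ (Hartogs' lemma). In particular,
\begin{equation}\label{eq:hartogs}
\varphi[P_n]\le\varphi_0+o(1)\quad\text{uniformly on }\bS.
\end{equation}

\subsection{Short time steps}
Equip $\sM$ with the Hilbert--Schmidt norm and let $B_R=\{|m|\le R\}$. For a polynomial $K$ on $\sM$ define
\begin{equation}\label{eq:Op}
\Op(K)P(Z)=K(\tfrac1n\nabla_g)P(gZ)\big|_{g=I}=\Bigl(\frac n\pi\Bigr)^4\int_{\sM}K(h^*)\,P((I+h)Z)\,e^{-n|h|^2}\,dh ,
\end{equation}
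where $dh$ is Lebesgue measure. The next proposition is proved in Section~\ref{sec:short}.

\begin{proposition}\label{prop:short}
Given $t>0$ and $R\ge1$, there is $\delta>0$ with the following property. If $0\le s\le s'\le t$ and $s'-s\le\delta$, then there are a holomorphic function $\Phi$ on $B_{2R}$, determined by $H,s,s'$, and polynomials $K_n$ of degree at most $n$ such that $|\Phi|\le\frac14$ and:
\begin{itemize}
\item[(a)] $\cU_n(s',s)=\Op(K_n)$, and $|K_ne^{-n\Phi}-1|\le\frac12$ on $B_R$ for large $n$.
\item[(b)] Let $m\in B_R$, $h=\nabla\Phi(m)$, $g=I+h$, and suppose that $gm=Z\Pi$. Then the flow~\eqref{eq:char} from time $s$ to time $s'$ takes $(Z,\Pi)$ to $(g^{-1}Z,\Pi g)$, and $\int_s^{s'}(H+\Pi\dot Z)\,d\tau=\Phi(m)-\tr(hm)$.
\end{itemize}
\end{proposition}

Fix $t<T$. Choose $R$ so large that $|M(\tau)|<R/8$ on $[0,t]$ for all solutions of $\dot M=[M,\nabla H]$ starting in a neighbourhood $\mathcal W\subset T^*\bS$ of $M_0(\bS)$. Divide $[0,t]$ into $N$ equal steps of length at most $\delta$, with corresponding $\Phi_j$ and $K_{n,j}$.

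Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$
\psi_j(m)=\chi(|m|/R)\Re\Phi_j(m)+\bigl(1-\chi(|m|/R)\bigr)\bigl(\tfrac14+|m|/R\bigr).
$$
Since $\deg K_{n,j}\le n$, we have $|K_{n,j}(m)|\le2e^{n/4}(|m|/R)^n$ outside $B_R$. Cauchy's estimates give $\nabla\Phi_j=O(1/R)$ and $\nabla^2\Phi_j=O(1/R^2)$ on $B_R$, with absolute constants. Hence, if $R$ was chosen large enough,
\begin{equation}\label{eq:psi}
|K_{n,j}|\le2e^{n\psi_j}\quad\text{and}\quad|\nabla\psi_j|\le\tfrac18\qquad\text{on all of }\sM .
\end{equation}
Here $d\psi_j=\Re\tr(\nabla\psi_j\,dm)$. For the same reason, the differentials of the two maps
\begin{equation}\label{eq:twomaps}
m\mapsto(I+\nabla\Phi_j(m))\,m,\qquad m\mapsto m\,(I+\nabla\Phi_j(m))
\end{equation}
are within $\frac12$ of the identity on $B_R$. So both maps are injective on $B_R$ and have holomorphic inverses $B_{R/8}\to B_{R/4}$.

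\subsection{The generating function}\label{subsec:gen}
Let $V=\sM^{2N}=\C^D$, where $D=8N$, with points $\xi=(h_j,m_j)_{j\le N}$. Put $\kappa(h)=\chi(2|h|)h$. Then $|\kappa|\le\frac12$, and $\kappa(h)=h$ for $|h|\le\frac14$. For $x=[Z]$ define
\begin{equation}\label{eq:S}
S(x,\xi)=\sum_{j=1}^N\bigl(\psi_j(m_j)-\Re\tr(h_jm_j)\bigr)+U_0\bigl((I+\kappa(h_1))\cdots(I+\kappa(h_N))Z\bigr)-\log|Z|.
\end{equation}
With $q=-\sum_j\Re\tr(h_jm_j)$, the function $S-q$ is $C^1$ with bounded first derivatives. We take $E_0=\{m_j=h_j^*\text{ for all }j\}$.

We also need $S$ in affine coordinates. Write $g_j=I+h_j$ and $g_1\cdots g_N\binom z1=\nu\binom W1$, and put
$$
\Psi(z,\xi)=\sum_j\bigl(\Phi_j(m_j)-\tr(h_jm_j)\bigr)+\log\nu .
$$
Where $|h_j|<\frac14$, $|m_j|<R/2$ and $z,W\ne\infty$, the functions $\Psi$ and $W$ are locally holomorphic. There $S=\Re\Psi+u_0\circ W-\frac12\log(1+|z|^2)$, with $u_0(w)=U_0\binom w1$.

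\begin{lemma}\label{lem:crit}
There is a holomorphic map $\iota:\mathcal W\to\bS\times V$ with the following properties.
\begin{itemize}
\item[(i)] The set $\{\partial_\xi S=0\}$ is parametrized bijectively by $w\mapsto\iota(M_0(w))$. At such a point $|h_j|\le\frac18$, $|m_j|\le R/4$, $x=X_t(w)$, $d_xS=M_t(w)$ and $S=A_t(w)$.
\item[(ii)] If $M_0$ is differentiable at $w$, then $d(\partial_\xi S)$ is surjective there, and $\partial_\xi^2S$ is non-degenerate if and only if $dX_t(w)$ is invertible.
\item[(iii)] Let $M(w,p)\in\mathcal W$ and $\iota(M(w,p))=(z,\xi)$ with $z\ne\infty$. At this point $W=w$ and $\partial_\xi(\Psi+pW)=0$. If $B$ is the complex Hessian of $\Psi+pW$ in $(z,\xi)$, then $B((0,\eta),\cdot)\in\C\,dW$ implies $\eta=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The equation $\partial_{m_j}S=0$ says that $h_j=\nabla\psi_j(m_j)$. Thus $|h_j|\le\frac18$, and $\kappa$ plays no role near a critical point. Put $Z_N=Z$, $Z_{j-1}=g_jZ_j$, $\Pi_0=2\partial_ZU_0(Z_0)$, $\Pi_j=\Pi_{j-1}g_j$ and $M^j=Z_j\Pi_j$. The equation $\partial_{h_j}S=0$ says that $m_j=Z_j\Pi_{j-1}$. This is equivalent to either of the equations
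\begin{equation}\label{eq:rec}
g_jm_j=M^{j-1},\qquad m_jg_j=M^j .
\end{equation}

We have $M^0=M_0(w)$ with $w=[Z_0]$. Suppose that $M^{j-1}$ lies on the characteristic issued from $w$. Then $|M^{j-1}|<R/8$, so $|m_j|<R/4$ and $h_j=\nabla\Phi_j(m_j)$. By Proposition~\ref{prop:short}(b), $(Z_j,\Pi_j)$ is the next point of this characteristic. By~\eqref{eq:twomaps}, the matrices $m_j$, $h_j$ and $M^j$ are holomorphic functions of $M^{j-1}$.

Conversely, this recursion can be run from any $M^0\in\mathcal W$. Together with $x=[(g_1\cdots g_N)^{-1}Z_0]$, it defines $\iota$. Summing the actions of the steps proves~(i).

The maps~\eqref{eq:twomaps} have invertible differentials, so the same recursion solves the linearized equations. Hence $\ker d(\partial_\xi S)$ is the image of $d(\iota\circ M_0)$, which has real dimension $2$. This gives~(ii).

The equations $\partial_\xi(\Psi+pW)=0$ are the same system with $M^0=M(W,p)$, and on its solutions $M^N=M(z,\partial_z(\Psi+pW))$. A vector $\eta$ as in~(iii), together with a suitable variation of $p$, therefore solves the linearized system with zero variation of $M^N$. Running the recursion backwards, by the second equation in~\eqref{eq:rec}, gives $\eta=0$.
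\end{proof}

The lemma remains valid, with the same $\psi_j$, for all initial conditions close to $\varphi_0$ in $C^1$. For smooth ones it says that~\eqref{eq:S} is a generating function. Moreover, $S$ depends on the initial condition in a $1$-Lipschitz way in the uniform norm. Thus $\varphi_t$ is well defined and is given by~\eqref{eq:minimax} with the function~\eqref{eq:S}.

The value $\varphi_t(x)$ is finite, because every admissible cycle meets $\{m_j=-h_j^*\text{ for all }j\}$, where $S$ is bounded below. It is continuous in $(t,x)$, because $S$ is so uniformly in $\xi$.

\subsection{The integral representation}
By~\eqref{eq:Op} and Proposition~\ref{prop:short}(a), $\cU_n(t,0)P_n(Z)$ is the integral over $E_0$ of the holomorphic $D$-form
$$
\omega_n=C_Nn^{4N}P_n(g_1\cdots g_NZ)\prod_{j=1}^NK_{n,j}(m_j)e^{-n\tr(h_jm_j)}\,d\xi,\qquad C_N\ne0 .
$$

\begin{lemma}\label{lem:form}
There are closed $D$-forms $\alpha_n$ on $V$, equal to $\omega_n$ where all $|h_j|\le\frac16$, such that $\cU_n(t,0)P_n(Z)=\int_\Gamma\alpha_n$ for every admissible $\Gamma$, and
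$$
|\alpha_n|\le|Z|^ne^{nS(x,\xi)+o(n)}\qquad\text{uniformly in }(x,\xi).
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:hartogs} and~\eqref{eq:psi}, $\omega_n$ satisfies this bound with $S$ replaced by the function $S^\sharp$ obtained by deleting $\kappa$ from~\eqref{eq:S}. Since $U_0-\log|\cdot|$ is bounded,
$$
S^\sharp-S\le C\sum_{j:\,|h_j|>1/4}|h_j| .
$$
Let $\theta:\sM\to[0,1]$ be smooth, equal to $0$ for $|h|\le\frac16$ and to $1$ for $|h|\ge\frac14$. Let $T_\lambda$ be the diffeomorphism of $V$ which replaces each $m_j$ by $m_j+\lambda\theta(h_j)h_j^*$. By~\eqref{eq:psi}, it adds at most $\lambda\theta(h_j)|h_j|(\frac18-|h_j|)$ to the $j$-th summand in~\eqref{eq:S}. So $S^\sharp\circ T_\lambda\le S$ for $\lambda=8C$.

Put $\alpha_n=T_{8C}^*\omega_n$. The bound follows because $dT_{8C}$ is bounded. The form $\omega_n$ has Gaussian decay on $T_\lambda E_0$, uniformly in $0\le\lambda\le8C$. Hence Stokes' theorem gives $\int_{E_0}\omega_n=\int_{E_0}\alpha_n=\int_\Gamma\alpha_n$.
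\end{proof}

A cycle which is nearly optimal in~\eqref{eq:minimax} at $x$ is nearly optimal in a neighbourhood of $x$. By compactness of $\bS$, Lemma~\ref{lem:form} therefore gives
\begin{equation}\label{eq:upper}
\varphi[\cU_n(t,0)P_n]\le\varphi_t+o(1)\quad\text{uniformly on }\bS .
\end{equation}

\subsection{The selected saddle point}
Call $x\in\bS$ \emph{regular} if, at every $w\in X_t^{-1}(x)$, the map $M_0$ is differentiable and $dX_t$ is invertible. The set $X_t^{-1}(x)$ is then discrete, hence finite. Call $x$ \emph{generic} if, in addition, $A_t$ is injective on this set and $x\notin\{\infty,X_t(\infty)\}$.

\begin{lemma}\label{lem:generic}
Almost every $x\in\bS$ is generic.
\end{lemma}

\begin{proof}
The maps $M_0$ and $X_t$ are of class $W^{1,r}$ with $r>2$. So $M_0$ is differentiable almost everywhere, and $X_t$ maps null sets to null sets~\cite{MM}. The points where $dX_t$ exists and is singular also have a null image. Thus almost every $x$ is regular.

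Let $\mathcal T_l$ be the closed set of points $X_t(w)=X_t(w')$ with $A_t(w)=A_t(w')$ and $\operatorname{dist}(w,w')\ge1/l$. Let $x_0$ be regular, with preimages $w_i$. If $x=X_t(w)$ is close to $x_0$, then $|w-w_i|=O(|x-x_0|)$ for some $i$. By Lemma~\ref{lem:crit}(i), in local coordinates,
\begin{equation}\label{eq:expand}
A_t(w)=A_t(w_i)+\langle M_t(w_i),x-x_0\rangle+o(|x-x_0|).
\end{equation}
The covectors $M_t(w_i)$ are distinct because the flow is injective. Hence $\mathcal T_l$ has density zero at $x_0$. By Lebesgue's density theorem, every $\mathcal T_l$ is a null set.
\end{proof}

Since $\partial_\xi(S-q)$ is bounded, $S(x,\cdot)$ satisfies the Palais--Smale condition. We use the deformation lemma~\cite[Lemma~2.3]{Wi} in the following form. Let $\mathcal O$ be a neighbourhood of the set of critical points at level $c$. Then there is $\gamma>0$ such that an admissible cycle in $\{S\le c+\gamma\}$ can be deformed into one in $\{S<c\}\cup\mathcal O$. The deformation does not increase $S$ and moves each point by at most $1$. In particular, $\varphi_t(x)$ is always a critical value.

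\begin{lemma}\label{lem:cycle}
Let $x$ be generic, let $\xi_0$ be the unique critical point of $S=S(x,\cdot)$ at level $c=\varphi_t(x)$, and let $E$ be the negative spectral subspace of its Hessian. Then $\dim_\R E=D$. For every small ball $\bD\subset E$ centred at $0$, there is an admissible cycle $\ell\cdot(\xi_0+\bD)+\Gamma'$ with $\ell\in\R\setminus\{0\}$ and $\max_{\Gamma'}S<c$.
\end{lemma}

\begin{proof}
Choose linear coordinates $\xi-\xi_0=(\eta_+,\eta_-)$ in which $E=\{\eta_+=0\}$ and $\nabla S=(\eta_+,-\eta_-)+o(|\eta|)$. In a small ball $\mathcal B$, we have $S<c$ where $\eta\neq0$ and $|\eta_+|\le|\eta_-|/2$. Elsewhere in $\mathcal B\setminus\{\xi_0\}$ we have $\eta_+\cdot\nabla_+S>0$. So contracting $\eta_+$ retracts $\mathcal B\cap\{S<c\}$ onto a punctured ball of $E$. It follows that $H_*(\mathcal B,\mathcal B\cap\{S<c\})$ is spanned by the class of $\xi_0+\bD$.

By the deformation lemma and subdivision, some admissible cycle is the sum of a chain in $\mathcal B$ and a chain in $\{S<c\}$. The first chain defines a class in $H_D(\mathcal B,\mathcal B\cap\{S<c\})$. If this class vanished, there would be an admissible cycle inside $\{S<c\}$. Since $S\to-\infty$ along $E_0$, the maximum of $S$ on that cycle would be attained and less than $c$, contradicting~\eqref{eq:minimax}. So the class is a non-zero multiple of $\xi_0+\bD$.
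\end{proof}

\subsection{Proof of Theorem~\ref{theo:main} given Proposition~\ref{prop:short} and Theorem~\ref{theo:saddle}}
Consider any subsequence, and let $x$ be generic. By Lemmas~\ref{lem:crit}(iii) and~\ref{lem:cycle}, Theorem~\ref{theo:saddle} below applies at $(x,\xi_0)$, with $b_n=\prod_jK_{n,j}e^{-n\Phi_j}$. It provides points $x_n\to x$ and $\xi_n\to\xi_0$ such that, for unit vectors $Z$ representing $x_n$,
$$
\limsup_{n\to\infty}\frac1n\log\Bigl|\int_{\xi_n+\bD}\alpha_n\Bigr|\ge\varphi_t(x).
$$

In the cycle of Lemma~\ref{lem:cycle}, replace $\xi_0+\bD$ by $\xi_n+\bD$ and a thin cylinder joining the two boundaries. On this cylinder and on $\Gamma'$, we have $S(x_n,\cdot)\le\varphi_t(x)-\gamma$ for some $\gamma>0$ and all large $n$. By Lemma~\ref{lem:form} these parts are negligible, so
$$
\limsup_{n\to\infty}\varphi[\cU_n(t,0)P_n](x_n)\ge\varphi_t(x).
$$
Thus no subsequence of the potentials tends to $-\infty$. By Hartogs' lemma, every $L^1$-limit point is at least $\varphi_t$ at all generic points. Together with~\eqref{eq:upper}, this proves the convergence.

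To prove~\eqref{eq:HJ}, let $x$ be generic and let $w_0$ correspond to $\xi_0$. For $(t',x')$ near $(t,x)$ we have $\varphi_{t'}(x')=A_{t'}(w)$ for some $w$ with $X_{t'}(w)=x'$. Continuity of $\varphi$ and genericity force $w\to w_0$, and then $|w-w_0|=O(|t'-t|+|x'-x|)$. By~\eqref{eq:action} and~\eqref{eq:expand}, $dA=\langle M,dX\rangle+\Re H\,dt$ at $(t,w_0)$. Hence $\varphi$ is differentiable at $(t,x)$, with $d_x\varphi=M_t(w_0)$ and $\partial_t\varphi=\Re H(t,M_t(w_0))$. \qed

\section{A saddle-point theorem with polynomial amplitude}\label{sec:saddle}

\subsection{Statement of the result}
The classical saddle-point method does not apply to $\omega_n$, because the factor $P_n$ may have about $n$ zeroes near the saddle and nothing is known about its phase. The following lower bound is a substitute.

\begin{theorem}\label{theo:saddle}
Let $\Psi$, $W$ and $b_n$ be holomorphic in a fixed neighbourhood of $y_0=(z_0,\xi_0)\in\C\times\C^D$, with $1/C\le|b_n|\le C$. Suppose that $\frac1n\log|P_n|\to u_0$ in $L^1$ near $w_0=W(y_0)$, where $u_0$ is continuous, subharmonic, and has a second-order Taylor expansion at $w_0$. Put $p_0=2\partial_wu_0(w_0)$ and assume the following.
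\begin{itemize}
\item[(a)] There is a continuous map $y(w,p)$, defined near $(w_0,p_0)$, such that $y(w_0,p_0)=y_0$, and $W=w$ and $\partial_\xi(\Psi+pW)=0$ at $y(w,p)$.
\item[(b)] If $B$ is the complex Hessian of $\Psi+p_0W$ at $y_0$ and $L=dW(y_0)$, then $B((0,\eta),\cdot)\in\C L$ implies $\eta=0$.
\item[(c)] The Hessian of $\Re\Psi+u_0\circ W$ at $y_0$ is negative definite on $\{0\}\times E$, where $E\subset\C^D$ has real dimension $D$.
\end{itemize}
Then, for every small ball $\bD\subset E$ centred at $0$, there are $z_n'\to z_0$ and $\xi_n\to\xi_0$ such that
$$
\limsup_{n\to\infty}\frac1n\log\Bigl|\int_{\xi_n+\bD}\bigl(b_ne^{n\Psi}\,P_n\circ W\bigr)(z_n',\xi)\,d\xi\Bigr|\ge\Re\Psi(y_0)+u_0(w_0).
$$
The same holds along any prescribed subsequence.
\end{theorem}

\subsection{Proof of Theorem~\ref{theo:saddle}}
We rescale at a point where $P_n$ is as large as possible.

\step{Choice of the centre}
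Let $\tilde u$ be the second-order Taylor polynomial of $u_0$ at $w_0$ plus $\eps|w-w_0|^2$. Take $\eps>0$ so small that (c) holds for $\tilde S=\Re\Psi+\tilde u\circ W$. On a small closed disk around $w_0$ we have $\tilde u\ge u_0$, with equality only at $w_0$.

The sub-mean inequality for $u_0$ shows that $\Delta\tilde u\ge0$, so $\tilde S$ is plurisubharmonic. Therefore $E$ contains no complex line, and $\C^D=E\oplus iE$.

Let $w_n$ maximize $\frac1n\log|P_n|-\tilde u$ on the disk. By $L^1$-convergence and Hartogs' lemma, the maximum tends to $0$ and $w_n\to w_0$. Put $p_n=2\partial_w\tilde u(w_n)$ and
$$
f_n(\omega)=e^{-\sqrt n\,p_n\omega}\,P_n(w_n+\omega/\sqrt n)/P_n(w_n).
$$
On disks exhausting $\C$ we have $|f_n|\le e^{\tilde u_2}$, where $\tilde u_2$ is the homogeneous quadratic part of $\tilde u$. By Montel's theorem, a subsequence converges locally uniformly to an entire function $f$ with $f(0)=1$.

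\step{The limiting integral}
Let $y_n=(z_n,\xi_n)=y(w_n,p_n)$ and $p_n'=\partial_z(\Psi+p_nW)(y_n)$. By~(a), $y_n$ is a critical point of $\Psi+p_nW-p_n'z$. Denote the integrand by $\mathcal I_n=b_ne^{n\Psi}P_n\circ W$, and for $y=(\zeta,\eta)$ put
$$
F_n(y)=e^{-\sqrt n\,p_n'\zeta}\,\mathcal I_n(y_n+y/\sqrt n)/\mathcal I_n(y_n).
$$
The functions $b_n$ are equicontinuous near $y_0$. So Taylor's formula gives, locally uniformly,
$$
F_n(y)\to F(y)=e^{B(y,y)/2}f(Ly).
$$
Moreover, $\log|F_n(y)|$ is at most a constant plus
$$
n\bigl(\tilde S(y_n+y/\sqrt n)-\tilde S(y_n)-d\tilde S(y_n)y/\sqrt n\bigr).
$$
For fixed $\zeta$ and $\eta\in\sqrt n\,\bD$, this is at most $C_\zeta-c|\eta|^2$ by~(c), provided $\bD$ is small. Hence
$$
\int_{\sqrt n\,\bD}F_n(\zeta,\eta)\,d\eta\longrightarrow J(\zeta):=\int_EF(\zeta,\eta)\,d\eta .
$$
Since $\frac1n\log|\mathcal I_n(y_n)|\to\Re\Psi(y_0)+u_0(w_0)$, it suffices to find $\zeta$ with $J(\zeta)\ne0$ and to take $z_n'=z_n+\zeta/\sqrt n$.

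\step{Absence of cancellation}
We have $|F|\le e^{Q}$, where $Q$ is half the Hessian form of $\tilde S$ at $y_0$. So $F$ has Gaussian decay on the translates of $\{0\}\times E$, locally uniformly in the translation. By Cauchy's theorem we may therefore translate $E$ in the definition of $J$. For $v=(v_0,v')\in\ker L$ this gives
$$
J(v_0)=\int_EF((0,\eta)+v)\,d\eta=e^{B(v,v)/2}\int_Ee^{B(v,(0,\eta))}F(0,\eta)\,d\eta .
$$
By~(b), no $\eta\ne0$ is annihilated by all the forms $B(v,(0,\cdot))$ with $v\in\ker L$. So these forms exhaust the dual of $\C^D=E\oplus iE$. If $J$ vanished identically, the Fourier transform of $F(0,\cdot)$ on $E$ would vanish. This contradicts $F(0,0)=1$. \qed

\section{Analysis of the short-time propagator}\label{sec:short}

In this section we prove Proposition~\ref{prop:short}. Related Fourier integral descriptions of non-unitary propagators, for short times or nearly self-adjoint generators, are given in~\cite{DZ,DL}. We need an exact formula with a polynomial symbol, and derive it directly.

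\step{Lifting the equation to matrices}
For an entire function $F$ on $\sM$ put $\langle F,P\rangle(Z)=F(\frac1n\nabla_g)P(gZ)|_{g=0}$. Only the homogeneous part of $F$ of degree $n$ matters. We have
$$
\langle e^{n\tr(\gamma m)},P\rangle=P(\gamma Z)\quad(\gamma\in\sM),\qquad\langle e^{n\tr m}K,P\rangle=\Op(K)P .
$$
Let $\hat\sE_{ab}=\frac1n\sum_cm_{ac}\,\partial/\partial m_{bc}$. Then $\sE_{ab}\langle F,P\rangle=\langle\hat\sE_{ab}F,P\rangle$. Indeed, this is immediate for the exponentials above, and their parts of degree $n$ span all forms of degree $n$.

Let $\hat\cH_n$ be obtained from~\eqref{eq:op} by replacing $\sE$ with $\hat\sE$. Choose an integer $l\geq 1$ such that the Taylor polynomial $F_s$ of $e^{n\tr m}$ of degree $ln$ satisfies $|F_se^{-n\tr m}-1|\le e^{-n}$ on $B_{3R}$. Solve $\partial_\tau F_\tau=n\hat\cH_n(\tau)F_\tau$ in the polynomials of degree at most $ln$. Then $\langle F_\tau,P\rangle=\cU_n(\tau,s)P$.

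Write $\|\cdot\|_\rho$ for the supremum norm on $B_\rho$. By Bernstein's inequality, the operators $\hat\sE_{ab}$ are bounded on this space of polynomials in the norm $\|\cdot\|_{3R}$, uniformly in $n$. Thus $\|F_\tau\|_{3R}\le e^{Cn}$.

\step{The phase}
For small $\delta$ and $s\le\tau\le s'$, the method of characteristics gives a holomorphic solution of
$$
\partial_\tau\Theta_\tau=H(\tau,m\nabla\Theta_\tau),\qquad\Theta_s=\tr m,
$$
on $B_{4R}$, with $|\Theta_\tau-\tr m|\le\frac14$. Put $\Phi=\Theta_{s'}-\tr m$. With $g=\nabla\Theta_\tau$, the characteristic system is
$$
\dot m=-\nabla H(\tau,mg)\,m,\qquad\dot g=g\,\nabla H(\tau,mg),\qquad g(s)=I .
$$
The product $gm$ is constant. If it equals $Z\Pi$, then $(g^{-1}Z,\Pi g)$ solves the equations in~\eqref{eq:char}. Along this solution the derivative of $\Theta$ is $H+\tr(g\dot m)=H+\Pi\dot Z$, and its initial value is $\tr(gm)$. This proves~(b).

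\step{The amplitude}
Write $F_\tau=e^{n\Theta_\tau}b_\tau$, so that $\|b_\tau\|_{3R}\le e^{C_1n}$. We have $e^{-n\Theta}\hat\sE_{ab}e^{n\Theta}=(m\nabla\Theta)_{ab}+\hat\sE_{ab}$. So the terms of order $n$ cancel in the equation for $b_\tau$, and
$$
\partial_\tau b_\tau=\mathcal L(\tau)b_\tau,\qquad\mathcal L=\lambda_0+\sum_{|\beta|\ge1}n^{1-|\beta|}\lambda_\beta\,\partial^\beta .
$$
The sum is finite, and the $\lambda_\beta$ are holomorphic and bounded on $B_{3R}$, uniformly in $n$ and $\tau$.

We use Ovsyannikov's iteration, stopped after $n$ steps. For $1\le j\le n$, Cauchy's estimate with a loss of radius $R/j$ bounds $\mathcal L$ by $C_2j$, because $n^{1-|\beta|}j^{|\beta|}\le j$. Hence
$$
\|\mathcal L(\tau_1)\cdots\mathcal L(\tau_j)f\|_{2R}\le(C_2j)^j\|f\|_{3R}.
$$
Now iterate $b_\tau=b_s+\int_s^\tau\mathcal Lb$ exactly $n$ times. The $j$-th time simplex has volume at most $\delta^j/j!$, so
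$$
\|b_{s'}-b_s\|_{2R}\le2\sum_{j=1}^{n-1}(eC_2\delta)^j+(eC_2\delta)^ne^{C_1n}.
$$
The constants $C_1$ and $C_2$ do not depend on $\delta$ when it is small. We may therefore choose $\delta$ so that the right-hand side is at most $\frac14$.

\step{Truncation}
Let $K_n$ be the Taylor polynomial of degree $n$ of $e^{-n\tr m}F_{s'}=e^{n\Phi}b_{s'}$. Then $e^{n\tr m}K_n$ and $F_{s'}$ have the same part of degree $n$, so $\Op(K_n)=\cU_n(s',s)$. On $B_R$ the truncation error is at most $2^{-n}\cdot2e^{n/4}$, while $|e^{n\Phi}|\ge e^{-n/4}$. Since $\sqrt e<2$, this proves~(a). \qed

\section{Powers of an operator: Proof of Theorem~\ref{theo:powers}}\label{sec:powers}

Fix $0<t_0<t_1<t_*$ and write $v_{n,k}=\varphi[\frac{n^k}{k!}\cA_n^kP_n]$. The operators $\cA_n$ are uniformly bounded for $\|\cdot\|$ by Bernstein's inequality. Hence $v_{n,[t_1n]}$ has an $L^1$-limit point $v$. We start from
$$
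\frac{n^k}{k!}\cA_n^k=\frac1{2\pi i}\oint_{|s|=1}e^{sn\cA_n}\frac{ds}{s^{k+1}}
$$
and treat the complex time $s$ as one more variable of integration. We confine it to an annulus by a barrier, and then show that the barrier is rarely felt.

\step{The minimax}
Choose $s_0\in(0,1)$ with $s_0\max|a\circ M_0|<t_0$. For integers $\rho\ge1$, choose smooth convex functions $\beta_\rho\le\beta_1$ on $(s_0/2,\rho+1)$ which vanish on $[s_0,\rho]$ and tend to $+\infty$ at both ends.

Since $a$ is complete, Sections~\ref{sec:reduction} and~\ref{sec:short} apply to the operator $s\cA_n$ on the time interval $[0,1]$, with the same $R$ and $N$ for all $|s|\le\rho+1$. The functions $\Phi_j$ and $K_{n,j}$ are holomorphic in $s$. The resulting function~\eqref{eq:S}, denoted $S^s$, has bounded derivative in $s$. Put
$$
\mathcal S_t(x;s,\xi)=S^s(x,\xi)-t\log|s|+\beta_\rho(|s|).
$$
Define $c_\rho(t,x)$ as in~\eqref{eq:minimax}, with $\{|s|=1\}\times E_0$ in place of $E_0$. The Palais--Smale condition holds, and $-\nabla\mathcal S_t$ points inwards near the boundary of the annulus. So the deformation lemma is still available. The proof of Lemma~\ref{lem:form} gives
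\begin{equation}\label{eq:upper2}
v_{n,[tn]}\le c_\rho(t,\cdot)+o(1).
\end{equation}

The equation for $\Theta$ gives $\partial_s\Phi_j=a(m(I+\nabla\Phi_j))/N$, and $a$ is conserved along characteristics. Hence, at a critical point of $\mathcal S_t(x;\cdot)$,
\begin{equation}\label{eq:seq}
s\,a(M_0(w))=t-|s|\beta_\rho'(|s|).
\end{equation}
For $t\ge t_0$ this excludes $|s|\le s_0$. For $s_0<|s|\le\rho$ it says that $s=t/a(M^0)=t/a(M^N)$. Thus $s$ is a holomorphic function of either end of the characteristic. The proofs of Lemmas~\ref{lem:crit} and~\ref{lem:generic} therefore apply unchanged to the critical points with $|s|\le\rho$, with $(s,\xi)$ in place of $\xi$.

\step{The barrier is rarely felt}
The function $c_\rho$ is Lipschitz in $t$, with $\partial_tc_\rho\le\log(2/s_0)$. By~\eqref{eq:upper2}, $c_\rho(t_1,\cdot)\ge v$.

We also have $c_\rho(t_0,\cdot)\le C$ with $C$ independent of $\rho$. Indeed, replacing $\beta_\rho$ by $\beta_1$ can only increase the minimax, and the new minimax is a critical value. At the corresponding critical point $S^s$ is an action with $|s|\le2$, and $\beta_1(|s|)$ is bounded by~\eqref{eq:seq}.

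It follows that, for $\rho\ge8$, the set of $t\in[t_0,t_1]$ with $\partial_tc_\rho(t,x)\le2-\log\rho$ has measure at most $(C'+|v(x)|)/(\log\rho-2)$. By Fubini's theorem, for almost every $t$ and then almost every $x$, there is $\rho\ge8$ such that
\begin{equation}\label{eq:slope}
\partial_tc_\rho(t,x)>2-\log\rho .
\end{equation}

Fix such $t$, $x$ and $\rho$, with $x$ generic, and put $c=c_\rho(t,x)$. For small $\eps>0$ there is an admissible cycle on which $\mathcal S_{t-\eps}<c+(\log\rho-2)\eps$. On this cycle $\mathcal S_t\le c+O(\eps)$, and $\mathcal S_t<c$ wherever $|s|\ge\rho e^{-2}$.

Apply the deformation lemma. Since points move by at most $1$, we still have $\mathcal S_t<c$ wherever $|s|\ge\rho/2$. The new cycle cannot lie entirely below level $c$. So there is a critical point at level $c$ with $|s|\le\rho/2$. By genericity it is unique and non-degenerate, and the cycle lies below $c$ outside a small ball around it. The proof of Lemma~\ref{lem:cycle} and Theorem~\ref{theo:saddle} now apply as before, with phase $\Psi-t\log s$. Thus every limit point of $v_{n,[tn]}$ is at least $c$ at $x$.

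In view of~\eqref{eq:upper2}, for almost every $t\in[t_0,t_1]$,
\begin{equation}\label{eq:powerlimit}
v_{n,[tn]}\longrightarrow\inf_\rho c_\rho(t,\cdot)\qquad\text{in }L^1 .
\end{equation}
The right-hand side is constructed from $a$ and $\varphi_0$ alone.

\step{From almost all to all but countably many times}
For a polynomial $Q$ of degree at most $n$, the function $Q'/(nQ)$ is the Cauchy transform of a measure of mass at most $1$. It is therefore bounded in $L^1(\sigma)$. Applying this to successive derivatives gives $\int\log^+|\cA_nQ/Q|\,d\sigma\le C$. Hence $\varphi_{n,k}=\varphi[\cA_n^kP_n]$ satisfies
$$
\|(\varphi_{n,k'}-\varphi_{n,k})^+\|_{L^1}\le C(k'-k)/n,\qquad k\le k' .
$$
At the times where~\eqref{eq:powerlimit} holds, put $\mathcal J(t)=\lim_n\int\varphi_{n,[tn]}\,d\sigma$. Then $\mathcal J(t)-Ct$ is non-increasing. If $t'<t<t''$, where $t'$ and $t''$ are such times, and if $k\sim tn$, then
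$$
\limsup_{n\to\infty}\|\varphi_{n,k}-\varphi_{n,[t'n]}\|_{L^1}\le2C(t''-t')+\mathcal J(t')-\mathcal J(t'').
$$
Unless $t$ is one of the countably many jumps of $\mathcal J$, the right-hand side tends to $0$ as $t',t''\to t$. This completes the proof. \qed

\begin{remark}
For trigonometric differentiation, $\cA_nz^j=i(j/n-\frac12)z^j$. If $t_*$ were finite, the coefficients of $P_n$ with $j\le n/4$ would be superexponentially small. Then $u_0(z)\le\frac14\log|z|+C$ in the unit disk, contradicting continuity at $0$. So $t_*=\infty$.
\end{remark}

\section{After the explosion time: Proof of Theorem~\ref{theo:counter}}\label{sec:counter}

Take $P_n=\sum_ja_jz^j$ monic, so that $|a_j|\le\binom nj$. The evolved polynomial is
$$
Q_n(t,z)=\sum_{0\le i\le j\le n}a_j\binom ji\,t^{j-i}z^i\prod_{l=i}^{j-1}\Bigl(\frac ln-\frac13\Bigr).
$$
It is monic in $z$, and $|Q_n|\le(1+t+|z|)^n$. So for every limit point $v$ of $\frac1n\log|Q_n(t,\cdot)|$, the mean of $v-\log|z|$ over the circle $|z|=\rho$ tends to $0$ as $\rho\to\infty$. If $\mu[Q_n(t,\cdot)]$ converged, any two limit points would differ by a constant, and hence would coincide.

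If $3$ divides $n$, the product vanishes whenever $i\le n/3<j$. All remaining terms have $j-i\le2n/3$. For $t\ge1$, the limit points along these $n$ therefore satisfy
$$
v(0)\le\log3+\tfrac23\log t .
$$

If $3$ does not divide $n$, then $Q_n(t,0)$ is a polynomial of degree $n$ in $t$. By Stirling's formula, the modulus $\prod_{l<n}|l/n-\frac13|$ of its leading coefficient is at least $e^{-2n}$ for large $n$. For every $\zeta\in\C$, the mean of $\log|t-\zeta|$ over $t\in[\tau,2\tau]$ is at least $\log\tau-2$. So the mean of $\frac1n\log|Q_n(t,0)|$ is at least $\log\tau-4$. By the lemmas of Fatou and Hartogs, there are $t\in[\tau,2\tau]$ and a limit point with
$$
v(0)\ge\log\tau-4 .
$$
For large $\tau$ the two bounds are incompatible. \qed

\end{document}
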